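\documentclass[a4paper,11pt,twoside,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{On Yang-Mills connections bubbling along closed minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n=m+4\geq 5$, and let $G$ be a compact Lie group. The critical points of the energy $\int_M|F_A|^2$ among $G$-connections are the solutions of the Yang-Mills equations
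\[D_A^*F_A=0.\]
By work of G. Tian \cite{Ti}, the energy lost along a sequence of solutions with bounded energy concentrates on an $m$-rectifiable set. If the limit connection is flat, this set carries a stationary varifold. We study the converse question of which submanifolds arise in this way. \\

Throughout, we assume that $H^1(M;\R)=0$ and that $S\subset M$ is a closed connected submanifold of dimension $m$ with oriented normal bundle $N$. Except in Theorem 1.3, $S$ is assumed to be minimal. Its Jacobi operator is $\nabla^*\nabla-Q$, where
\[Q(y,y)=|\langle h,y\rangle|^2+\sum_{i=1}^mR(e_i,y,y,e_i)\]
and $h$ is the second fundamental form. Let $r$ be the distance from $S$. We scale $g$ so that the exponential map identifies $\{r\leq3\}$ with a disc bundle in $N$. We fix a cut-off function $\chi=\chi(r)$ with $\chi=1$ for $r\leq1$ and $\chi=0$ for $r\geq2$. \\

S. Brendle \cite{Br} placed an $SU(2)$ instanton of charge one in each fibre of $N$. His gluing data are a normal field $v$, a positive function $\lambda$, and an $SU(2)$-structure on $N$, whose covariant derivative is a $1$-form $\theta$ with values in $\Lambda^2_+N$. His main theorem reduces the Yang-Mills equations to an equation $\Xi_\eps=0$ for these data. Up to an error $O(\eps^{1/64})$, this equation reads
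\begin{equation}\label{bal}
\Delta v+Qv=0,\qquad\frac{\Delta\lambda}{\lambda}+\frac14\tr Q-\frac14|\theta|^2=0,\qquad\frac{\dv(\lambda^2\theta)}{\lambda^2}=0.
\end{equation}
The equation $\Xi_\eps=0$ is left unsolved in \cite{Br}; in a special case it is solved modulo a four-dimensional obstruction. In this paper we construct exact solutions, for every structure group and every charge. For $SU(2)$ and charge one, we also prove that (\ref{bal}) is necessary. \\

Let $\mathcal M$ be the moduli space of anti-self-dual connections on a fixed non-trivial $G$-bundle over $S^4=\R^4\cup\{\infty\}$, framed at $\infty$. We give $\mathcal M$ the $L^2$-metric of $\R^4$, and denote by $\Theta$ the energy of its elements. For $G=SU(2)$ and charge $\kappa$ we have $\Theta=8\pi^2\kappa$. Let $\mathbf M\to S$ be the bundle with fibre $\mathcal M$ associated with $N$. For a section $\sigma$ of $\mathbf M$, put
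\[\E(\sigma)=\frac12\int_S|\nabla\sigma|^2-\frac14\int_S\int_{N_x}Q(y,y)\,|F_{\sigma(x)}|^2\,dy\,dx.\]
We call a smooth critical point of $\E$ \emph{balanced}. The functional is homogeneous under dilations and invariant under constant changes of the framing. We call a balanced section \emph{non-degenerate} if these two symmetries account for the whole kernel of the Hessian. \\

A sequence of connections $A_k$ \emph{becomes trivial outside $S$} if, over each compact subset of $M\setminus S$, we have $A_k\to0$ in $\C^1$ in suitable trivializations. It \emph{bubbles along $S$} if, in addition, $|F_{A_k}|^2\,dvol\rightharpoonup\Theta\,\mathcal H^m|_S$ and there are scales $\eps_k\to0$ with the following property. Whenever $x_k\to x$ in $S$, the connections $A_k$, magnified by $\eps_k^{-1}$ around $x_k$, have a subsequence which converges modulo gauge in $\C^1_{loc}(T_xM)$ to the pull-back of an element of $\mathbf M_x$. \\

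\begin{theorem}
Let $\sigma_0$ be a non-degenerate balanced section, and let $0<\alpha<1$. \\

(i) For every small $\eps>0$ there are a number $t_\eps$ with $|t_\eps|\leq\eps^\alpha$ and a smooth Yang-Mills connection $A_\eps$ for the metric $e^{t_\eps\chi r^2}g$. As $\eps\to0$, these connections bubble along $S$ at scale $\eps$, and the bubble at $x$ is $\sigma_0(x)$. \\

(ii) There is a function $f=O(r^{2+\alpha})$, smooth outside $S$ and arbitrarily small in $\C^{2,\alpha}(M)$, such that the single metric $e^fg$ has a sequence of Yang-Mills connections of class $\C^2$ which bubbles along $S$ with these bubbles.
\end{theorem}

In the setting of \cite{Br} we obtain a characterization, with no non-degeneracy hypothesis.

\begin{theorem}
For $G=SU(2)$ and charge one, the following are equivalent. \\

(a) There are metrics $g_k\to g$ in $\C^\infty$, for each of which $S$ is minimal, and smooth $g_k$-Yang-Mills connections $A_k$ which bubble along $S$. \\

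(b) For some spin structure on $N$, the positive spinor bundle of $N$ has a nowhere vanishing section $\psi$ with $\nabla^*\nabla\psi=\frac14(\tr Q)\,\psi$. \\

(c) The system (\ref{bal}) has a solution.
\end{theorem}

In the family $e^{t\chi r^2}g$, condition (b) holds only for a discrete set of $t$. Our last result concerns a single smooth metric. Its second part shows that the change of metric in Theorems 1.1 and 1.2 cannot be avoided.

\begin{theorem}
Suppose that $N$ is trivial and $\kappa\geq1$ is any integer, or that $N$ has an $SU(2)$-structure and $\kappa=1$. \\

(i) There is a smooth metric on $M$ which has a sequence of smooth $SU(2)$ Yang-Mills connections with $|F_{A_k}|^2\,dvol\rightharpoonup8\pi^2\kappa\,\mathcal H^m|_S$. \\

(ii) There is a smooth metric on $M$ for which $S$ is minimal and carries a non-degenerate balanced $SU(2)$ section of charge $\kappa$, but for which, whatever the group $G$, no sequence of non-flat Yang-Mills connections becomes trivial outside $S$.
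\end{theorem}

We do not treat non-trivial limit connections. Theorem 1.2 says nothing about sequences whose bubbles have incomparable sizes at different points of $S$. \\

In Sections 2 and 3, we collect facts about instantons and the model operator. \\

In Section 4, we attach an approximate solution to each section of $\mathbf M$. The component of its error along the moduli directions is, to leading order, the gradient of $\E$. \\

In Sections 5 and 6, we prove Theorem 1.1. We split the error along the moduli directions by means of the heat operator of $S$. The low frequencies are removed by changing the section and the metric. The high frequencies are removed by a linear correction. \\

In Sections 7 and 8, we prove Theorem 1.2. Necessity follows from the conservation of the stress-energy tensor, once we know that nothing is lost at order $\eps^2$. \\

In Section 9, we prove Theorem 1.3. \\

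The weighted spaces and the fibrewise projection come from \cite{Br}; compare also F. Pacard and M. Ritor\'e \cite{PR}. S. Donaldson and E. Segal \cite{DS} suggested that (\ref{bal}) should be read as an equation for harmonic sections of $\mathbf M$. The connection attached to a section is due to them and to A. Haydys \cite{Ha}. The closest existence results are those of T. Walpuski \cite{Wa2,Wa3}, for the first order $G_2$ and $Spin(7)$ instanton equations and calibrated $S$. From \cite{DS,Wa2} we take the idea of compensating for the dilations by a parameter in the geometry. \\

For Yang-Mills-Higgs functionals in codimensions two and three, non-degeneracy of the submanifold and topological conditions suffice; see G. De Philippis and A. Pigati \cite{DP} and M. Badran \cite{Ba}. Theorems 1.2 and 1.3 show that codimension four is different. We remove the framing obstruction by gauge invariance, much as the phase is treated in \cite{Ba}. Obstructions to bubbling in dimension four are studied in \cite{Ga,WY}. \\

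\section{Framed instantons on $\R^4$}

We use the norm $|F|^2=\sum_{a<b}|F_{ab}|^2$, with the inner product $-\tr(\xi\xi')$ in the case of $\mathfrak{su}(2)$. Let $\LL_A$ be the sum of $D_AD_A^*$ and the linearization of $D_A^*F_A$. Thus
\[\LL_Aa=\nabla_A^*\nabla_Aa+2\sum_c[F_A(e_c,\cdot),a(e_c)]+\mathrm{Ric}(a).\]
On $\R^4$ we have $D_A^*F_A=2D_A^*F_A^+$, hence
\begin{equation}\label{weitz}
\LL_Aa=2D_A^*D_A^+a+D_AD_A^*a+2\sum_c[F_A^+(e_c,\cdot),a(e_c)].
\end{equation}

The following facts are standard; see \cite{Ta} and \cite[Section 3]{Wa2}. The space $\mathcal M$ is a smooth manifold and carries a universal family. Its tangent space at $B$ is
\[\K_B=\{z:\ D_B^*z=0,\ D_B^+z=0,\ z\to0\text{ at infinity}\},\]
and $\nabla_B^jz=O(r^{-3-j})$ for $z\in\K_B$. We write $\pr$ for the $L^2$-projection onto $\K_B$. \\

Parallel transport of the framing along rays defines the \emph{radial gauge} on $\R^4\setminus\{0\}$. Taylor expansion at $\infty\in S^4$ shows that in this gauge
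\begin{equation}\label{rad}
B=r^{-4}\sum b_{\alpha\beta}\,y_\alpha\,dy_\beta+O(r^{-4}),\qquad b_{\alpha\beta}=-b_{\beta\alpha}.
\end{equation}
The decay estimates of this section persist under differentiation with respect to $B\in\mathcal M$, and gain a factor $r^{-1}$ under differentiation in $y$.

\begin{lemma}
(i) Let $\dot B$ be the derivative of a family in $\mathcal M$ which is in radial gauge for $r\geq1$. There is a unique $u=O(r^{-2})$ with $\dot B-D_Bu\in\K_B$. \\

(ii) For $\xi\in\mathfrak g$ there is a unique $u_\xi=\xi+O(r^{-2})$ such that $\xi^\#:=D_Bu_\xi\in\K_B$.
\end{lemma}

\textbf{Proof.}
The leading term in (\ref{rad}) is divergence free. So $D_B^*\dot B$ and $D_B^*D_B\xi$ are $O(r^{-5})$. The Newtonian potential of $(1+r)^{-5}$ is $O(r^{-2})$. By Kato's inequality and the maximum principle, an equation $D_B^*D_Bu=O(r^{-5})$ therefore has a unique decaying solution, and this solution is $O(r^{-2})$. The same argument applies to the differentiated equations. Finally, $D_B^+\dot B=0$ and $D_B^+D_Bu=[F_B^+,u]=0$. \qed \\

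The form in (i) is the tangent vector of the family. The forms $\xi^\#$ are the infinitesimal changes of framing.

\begin{lemma}
(i) Let $X=w+\beta y$ with $w\in\R^4$ and $\beta\in\R\oplus\Lambda^2_+\R^4$. Then $\iota_XF_B\in\K_B$, and this is the derivative of the pull-back of $B$ by the flow of $X$. \\

(ii) If $u$ and the self-dual form $\Omega$ are $O(r^{-2})$, then $\pr D_Bu=\pr D_B^*\Omega=0$. \\

(iii) For $z\in\K_B$, the part of $D_{B+z}^*F_{B+z}$ which is quadratic in $z$ equals $D_B^*[z\wedge z]^+$.
\end{lemma}

\textbf{Proof.}
The form $D_B\iota_XF_B$ is the covariant Lie derivative of $F_B$. It is anti-self-dual because $X$ is conformal. Next, $D_B^*\iota_XF_B$ is a contraction of $F_B$ with the self-dual form $dX^\flat$, so it vanishes. In radial gauge, $L_XB=\iota_XF_B+D_B(B(X))$ with $B(X)=O(r^{-2})$. This gives (i). Part (ii) is an integration by parts. Part (iii) follows from $2F_{B+z}^+=[z\wedge z]^+$. \qed \\

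We shall also use the pointwise identity
\begin{equation}\label{conf}
\langle\iota_XF_B,\iota_YF_B\rangle=\tfrac12\langle X,Y\rangle\,|F_B|^2.
\end{equation}

\section{The model operator on $\R^m\times\R^4$}

Fix $0<\nu<\frac1{30}$ with $4\nu<1-\alpha$. The next result is a version of \cite[Proposition 3.3]{Br}; see also the appendix of \cite{Wa1}.

\begin{proposition}
Pull back $B\in\mathcal M$ to $\R^m\times\R^4$. If $\LL_Ba=0$ and $|a(x,y)|\leq C(1+|y|)^{-1-\nu}$, then $a$ is the pull-back of an element of $\K_B$.
\end{proposition}

\textbf{Proof.}
By (\ref{weitz}), $\LL_B$ is the sum of $-\Delta_x$ and a nonnegative operator on $\R^4$. The derivatives $\partial_x^ja$ solve the same equation. By interior estimates they are $O((1+|y|)^{-1-\nu-j})$, so for $j\geq1$ they are bounded in $L^2(\{x\}\times\R^4)$. Testing with a cut-off function in $x$ gives
\[\int_{|x|<R}|\partial_x^{j+1}a|^2\leq CR^{-2}\int_{|x|<2R}|\partial_x^ja|^2\qquad(j\geq1).\]
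By iteration, $\partial_x^ja=0$ for large $j$. Since $a$ is bounded, it is independent of $x$. An integration by parts on $\R^4$ now shows that the components along $\R^m$ are parallel, hence zero, and that $D_B^+a=0$ and $D_B^*a=0$. \qed

\section{The approximate solutions}

Let $e_i$ be the horizontal lifts to $N$ of an orthonormal frame of $S$, and let $e_\alpha$ be an orthonormal frame of $N$, viewed as vertical vector fields. Let $g_0$ be the metric for which these vectors are orthonormal. The derivatives $D_i,D_\alpha$ are formed with the pull-backs of the connections on $TS$ and $N$, coupled to the connection under discussion. We write $a^\perp$ for the vertical part of a form and $a^\top=a-a^\perp$. Since $S$ is minimal, the usual expansion in Fermi coordinates gives
\begin{equation}\label{fermi}
\begin{aligned}
&g(e_i,e_j)=\delta_{ij}+O(r),&&\det(g(e_i,e_j))^{\frac12}=1-\tfrac12Q(y,y)+O(r^3),\\
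&g(e_i,e_\alpha)=O(r^2),&&g(e_\alpha,e_\beta)=\delta_{\alpha\beta}+O(r^2).
\end{aligned}
\end{equation}

A section $\sigma$ of $\mathbf M$ determines a $G$-bundle over $N$ with a connection along each fibre. We trivialize it for $r\geq1$ by the radial gauge. Extend the fibrewise connections to a connection whose horizontal components vanish for $r\geq1$. Then correct the horizontal components by Lemma 2.1(i). The result is a connection $B$ with $B(e_i)=O(r^{-2})$ and
\[E_i:=F_B(e_i,\cdot)^\perp=\nabla_i\sigma\in\K_\sigma,\qquad F_B(e_i,e_j)=O(r^{-2}).\]

\begin{lemma}
The $L^2$-gradient of $\E$ is $\tau(\sigma)=\pr\big(-\sum_iD_iE_i+\iota_{Qy}F_\sigma\big)$.
\end{lemma}

\textbf{Proof.}
Given a variation $\sigma_s$, carry out the construction over $S\times\R$. By the Bianchi identity, $D_sE_i-D_iE_s$ is the vertical derivative of a section which is $O(r^{-2})$. It is therefore orthogonal to $\K_\sigma$. So the first term of $\E$ has derivative $-\int\sum_i\langle D_iE_i,E_s\rangle$. The second has derivative $-\frac12\int Q(y,y)\langle F_\sigma,D_\sigma E_s\rangle=\int\langle\iota_{Qy}F_\sigma,E_s\rangle$. \qed \\

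Let $s_\eps(x,y)=(x,y/\eps)$. We define a connection $A$ on $M$ by $A=s_\eps^*B$ for $r\leq1$, and by $A=\chi\,s_\eps^*B$ on the trivial bundle for $r\geq1$. With $\rho=(\eps^2+r^2)^{1/2}$, we have
\begin{equation}\label{curv}
F_{A,\alpha\beta}=O(\eps^2\rho^{-4}),\qquad F_{A,i\alpha}=O(\eps^2\rho^{-3}),\qquad F_{A,ij}=O(\eps^2\rho^{-2}).
\end{equation}
Here a derivative $D_\alpha$ costs a factor $\rho^{-1}$, while $D_i$ costs nothing. \\

Let $\|u\|_{\C^{l,\nu}_\mu}$ be the supremum over $p\in M$ of $\rho(p)^\mu$ times the scale invariant $\C^{l,\nu}$-norm of $u$ on the ball of radius $c\rho(p)$ around $p$, for a small fixed $c$. Until the end of Section 6, $u=O(K\rho^{-\mu})$ means $\|u\|_{\C^\nu_\mu}\leq CK$. \\

We only consider sections $\sigma=\exp_{\sigma_0}\eta$, where $\eta$ is a smooth section of $\K:=\K_{\sigma_0}$ which is small in $\C^4$. We identify $\K_\sigma$ with $\K$ by parallel transport. We identify the $G$-bundles along the same paths, compatibly with the radial gauges, so that $A$ depends continuously on $\eta$. The norms are taken with the connection for $\eta=0$. All constants are independent of $\eps$ and $\eta$. If $g$ varies in a $\C^\infty$-compact family of metrics which agree on $\{r\leq3\}$, the proofs below give uniform constants, and all operators depend continuously on $g$. \\

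For a section $\zeta$ of $\K$, define the vertical $1$-form $Z\zeta=\chi\,s_\eps^*\zeta$. For a $1$-form $e$, define the section $\Pi e$ of $\K$ by
\[\int_{N_x}\langle e^\perp-Z\Pi e,Z\zeta\rangle\,dy=0\qquad\text{for all $x\in S$ and $\zeta\in\K_x$.}\]

\begin{lemma}
We have $Z\zeta=O(\eps^2\rho^{-3}\|\zeta\|_{\C^\nu})$ and
\begin{equation}\label{Pi}
\|\Pi e\|_{\C^\nu(S)}\leq C\eps^{1-\mu-\nu}\,\|e\|_{\C^\nu_\mu}\qquad\text{for $\mu>1$.}
\end{equation}
If $e$ is a $\C^\nu$ family of vertical $1$-forms on $N$ of size $K(1+r)^{-3}$, then $\|\Pi(\chi s_\eps^*e)-\pr e\|_{\C^\nu}\leq CK\eps^2$.
\end{lemma}

\textbf{Proof.}
The first claim is the decay of the elements of $\K$. The last claim follows from $\int_{|y|>1/\eps}|y|^{-6}\,dy\leq C\eps^2$. For the same reason, the Gram matrix of $Z$ on a fibre is $\eps^2(1+O(\eps^2))$. Hence $|\Pi e|\leq C\int_{r<2}|e|\rho^{-3}\,dy\leq C\eps^{1-\mu}\|e\|_{\C^\nu_\mu}$. This also bounds the H\"older quotient for points at distance at least $c\eps$. Closer fibres are compared by parallel transport, which costs a factor $\rho^{-\nu}\leq\eps^{-\nu}$. \qed

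\begin{proposition}
We have $D_A^*F_A=O(\eps^2\rho^{-3})$ and
\[\|\Pi D_A^*F_A-\tau(\sigma)\|_{\C^\nu(S)}\leq C\eps^{1-\nu}.\]
\end{proposition}

\textbf{Proof.}
For $r\geq1$ the error is $O(\eps^2)$, so let $r\leq1$. On $2$-forms, write $\langle F,F'\rangle_g\,dvol_g=\langle\mathcal GF,F'\rangle_{g_0}\,dvol_{g_0}$. Then $D_A^*F_A=(1+O(r))\,D_A^{*_{g_0}}\mathcal GF_A$. \\

In dimension four, the first variation of this pairing with respect to the metric interchanges $\Lambda^2_+$ and $\Lambda^2_-$. So (\ref{fermi}) and (\ref{curv}) give
\[(\mathcal GF_A)^\perp=\big(1-\tfrac12Q(y,y)\big)F_A^\perp+q\,F_A^\perp+O(\eps^2\rho^{-1}),\]
where $q:\Lambda^2_-\to\Lambda^2_+$ is homogeneous quadratic in $y$. The mixed part of $\mathcal GF_A$ is $s_\eps^*E+O(\eps^2\rho^{-2})$, and the horizontal part is $O(\eps^2\rho^{-2})$. These errors can be differentiated as in (\ref{curv}). The vertical part of $[e_i,e_j]$ is $O(r)$. Hence every $2$-form $\Omega$ satisfies
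\begin{align*}
(D^{*_{g_0}}\Omega)_\alpha&=-\sum_\beta D_\beta\Omega_{\beta\alpha}-\sum_iD_i\Omega_{i\alpha}+\sum_{i,j}O(r)\,\Omega_{ij},\\
(D^{*_{g_0}}\Omega)_i&=\sum_\alpha D_\alpha\Omega_{i\alpha}-\sum_jD_j\Omega_{ji}.
\end{align*}
Since $D_\sigma^*E_i=0$, the horizontal part of $D_A^*F_A$ is $O(\eps^2\rho^{-3})$. Since $D_\sigma^*F_\sigma=0$, the vertical part is
\[s_\eps^*\Big(-\sum_iD_iE_i+\iota_{Qy}F_\sigma+D_\sigma^*(qF_\sigma)\Big)+O(\eps^2\rho^{-2}).\]
Now apply Lemmas 2.2(ii), 4.1 and 4.2. \qed

\section{Uniform estimates for the linear problem}

Let $\square=\nabla^*\nabla$ on sections of $\K$. In this section and the next, we abbreviate $\|b\|_X=\|b\|_{\C^{2,\nu}_{1+\nu}}$ and $\|e\|_Y=\|e\|_{\C^\nu_{3+\nu}}$.

\begin{lemma}
(i) The form $\mathcal R\zeta=\LL_AZ\zeta-Z\square\zeta$ satisfies
\[\eps^{-1}\|\mathcal R\zeta\|_Y+\eps^\nu\|\Pi\mathcal R\zeta\|_{\C^\nu}\leq C\|\zeta\|_{\C^{1,\nu}}+C\eps\|\zeta\|_{\C^{2,\nu}}.\]
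(ii) If $\Pi b=0$, then $\|\Pi\LL_Ab\|_{\C^\nu}\leq C\eps^{-1-2\nu}\|b\|_X$.
\end{lemma}

\textbf{Proof.}
Along $S$ we have $\nabla_{e_\alpha}e_\beta=0$, and the normal part of $\sum_i\nabla_{e_i}e_i$ vanishes. Together with (\ref{fermi}) and (\ref{curv}), this gives
\begin{equation}\label{Lsplit}
\begin{aligned}
(\LL_Aa)^\perp={}&\LL^\perp a^\perp-\sum_iD_iD_ia^\perp+O(r)\,D_H^2a+O(r^2)\,D^2a\\
&+O(1)\,D_Ha+O(r)\,Da+O(1)\,a+O(\rho^{-1})\,a^\top.
\end{aligned}
\end{equation}
Here $D_H$ stands for the derivatives $D_i$, and $\LL^\perp$ is the operator $\LL$ of the restriction of $A$ to the flat fibre. If $a$ is vertical, then $(\LL_Aa)^\top=O(1)\,Da+O(\rho^{-1})\,a$, because the symbol of $\LL_A$ is scalar. The form $\LL^\perp Z\zeta$ is supported in $\{1\leq r\leq2\}$ and has size $\eps^2|\zeta|$. Therefore
\begin{align*}
(\mathcal R\zeta)^\perp&=O(\eps^2\rho^{-3}\|\zeta\|_{\C^{1,\nu}})+O(\eps^2\rho^{-2}\|\zeta\|_{\C^{2,\nu}}),\\
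(\mathcal R\zeta)^\top&=O(\eps^2\rho^{-4}\|\zeta\|_{\C^{1,\nu}}).
\end{align*}
Since $\Pi$ only sees the vertical part, (i) follows from (\ref{Pi}). \\

For $a=b$, the error terms in (\ref{Lsplit}) are $O(\rho^{-2-\nu}\|b\|_X)$, and we apply (\ref{Pi}) with $\mu=2+\nu$. It remains to pair the two main terms with $Z\zeta$, where $\zeta$ belongs to a local frame of $\K$. In the first term we move $\LL^\perp$ onto $Z\zeta$; its projection is then $O(\|b\|_X)$. For the second, we differentiate $\int_{N_x}\langle b^\perp,Z\zeta\rangle=0$ twice:
\[-\int_{N_x}\langle D_iD_ib^\perp,Z\zeta\rangle=\int_{N_x}2\langle D_ib^\perp,D_iZ\zeta\rangle+\langle b^\perp,D_iD_iZ\zeta\rangle.\]
The horizontal derivatives of $Z\zeta$ are $O(\eps^2\rho^{-3})$. So the proof of (\ref{Pi}) applies again with $\mu=2+\nu$. \qed

\begin{proposition}
If $\eps$ is small and $\Pi b=0$, then $\|b\|_X\leq C\|\LL_Ab\|_Y$.
\end{proposition}

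\textbf{Proof.}
Otherwise the Schauder estimates yield $\eps_k\to0$, forms $b_k$ and points $p_k$ with $\Pi b_k=0$, $\|\LL_Ab_k\|_Y\to0$ and
\[\sup\rho^{1+\nu}|b_k|=\rho(p_k)^{1+\nu}|b_k(p_k)|=1.\]
We pass to a subsequence, and rescale by $\rho(p_k)$ if this tends to zero. We obtain a non-zero limit $b$. There are three cases. \\

(i) $\rho(p_k)$ is bounded from below. Then $b$ is harmonic on $M\setminus S$ and $|b|\leq r^{-1-\nu}$. As $1+\nu<2$, the singularity is removable. So $b=0$, because $H^1(M;\R)=0$. \\

(ii) $\rho(p_k)\to0$ and $\rho(p_k)/\eps_k\to\infty$. In the same way, $b$ is harmonic on $\R^m\times\R^4$ with $|b|\leq|y|^{-1-\nu}$. The mean value property gives $b=0$. \\

(iii) $\rho(p_k)/\eps_k$ is bounded. By Proposition 3.1, $b\in\K_B$ for the limiting instanton $B$. The condition $\Pi b_k=0$ passes to the limit by dominated convergence, so $b=0$. \\

Each case gives a contradiction. \qed \\

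Put $\delta=\eps^{10\nu}$ and
\[\mathbb S=e^{-\delta\square},\qquad\mathbb G=\int_0^\delta e^{-s\square}\,ds,\qquad\text{so that}\quad\square\mathbb G+\mathbb S=1.\]
The heat operator satisfies $\|e^{-s\square}\phi\|_{\C^{l,\nu}}\leq Cs^{-l/2}\|\phi\|_{\C^\nu}$ for $0<s\leq1$. With the Schauder estimates for $\square$, this gives
\begin{equation}\label{heat}
\eps^{-5\nu}\|\mathbb G\phi\|_{\C^{1,\nu}}+\|\mathbb G\phi\|_{\C^{2,\nu}}+\|\mathbb S\phi\|_{\C^\nu}+\eps^{10\nu}\|\mathbb S\phi\|_{\C^{2,\nu}}\leq C\|\phi\|_{\C^\nu}.
\end{equation}

\begin{proposition}
Let $\eps$ be small. For each $1$-form $e$ of class $\C^\nu$ there is a unique pair $(b,\phi)\in\C^{2,\nu}(M)\times\C^\nu(S)$ with $\Pi b=0$ and
\[\mathbb T(b,\phi):=\LL_A(b+Z\mathbb G\phi)+Z\mathbb S\phi=e.\]
It depends continuously on $e$ and $\eta$, and
\[\|\phi\|_{\C^\nu}\leq C\|\Pi e\|_{\C^\nu}+C\eps^{-1-2\nu}\|e\|_Y,\qquad\|b\|_X\leq C\|e\|_Y+C\eps^{1+5\nu}\|\phi\|_{\C^\nu}.\]
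\end{proposition}

\textbf{Proof.}
The equation reads $\LL_Ab+Z\phi+\mathcal R\mathbb G\phi=e$. Proposition 5.2, Lemma 5.1(i) and (\ref{heat}) give the second estimate. Applying $\Pi$ and using Lemma 5.1, we get
\[\|\phi\|_{\C^\nu}\leq\|\Pi e\|_{\C^\nu}+C\eps^{-1-2\nu}\|b\|_X+C\eps^{4\nu}\|\phi\|_{\C^\nu}.\]
We insert the second estimate and absorb the term $C\eps^{3\nu}\|\phi\|_{\C^\nu}$. This gives the first estimate. In particular, $\mathbb T$ is injective. \\

The operator $\mathbb G:\C^\nu\to\C^{2,\nu}$ is Fredholm of index zero, since $(1+\square)\mathbb G-1$ is compact. The map $(b,\zeta)\mapsto b+Z\zeta$ is an isomorphism from $\ker\Pi\times\C^{2,\nu}(S)$ onto $\C^{2,\nu}(M)$. Moreover, $\LL_A$ has index zero and $Z\mathbb S$ is compact. So $\mathbb T$ has index zero and is bijective. Finally, $(b,\phi)\mapsto(\mathbb T(b,\phi),\Pi b)$ is an isomorphism between fixed Banach spaces which depends continuously on $\eta$. Hence so does its inverse. \qed

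\section{Solution of the nonlinear problem}

A connection is Yang-Mills for the metric $e^{2f/m}g$ if and only if
\[e^{-f}D_A^*(e^fF_A)=D_A^*F_A-\iota_{\nabla f}F_A=0.\]
Let $\sigma_0$ be balanced and non-degenerate, with Hessian $\mathcal H$. We fix a function $V$ on $N$ with
\begin{equation}\label{trans}
\int_Nr\,\partial_rV\,|F_{\sigma_0}|^2\neq0.
\end{equation}
We use two kinds of $V$. The first is $V=c(x)r^2$ with $c\geq0$ and $c\not\equiv0$. The second is $V=V(r)\in\C_c^\infty((1,\infty))$. A function of the second kind exists. Otherwise $r\int_{|y|=r}|F_{\sigma_0}|^2$ would be constant for $r>1$, hence zero, whereas instantons are real analytic. Put $\upsilon(\sigma)=-\pr(\partial_rV\,\iota_{\partial_r}F_\sigma)$.

\begin{lemma}
There is a linear map $\phi\mapsto(\eta,t,\xi)\in\Gamma(\K)\times\R\times\mathfrak g$ such that
\[\mathcal H\eta+t\,\upsilon(\sigma_0)+\xi^\#=\phi,\qquad|t|+|\xi|\leq C\|\phi\|_{\C^0},\qquad\|\eta\|_{\C^{4,\nu}}\leq C\|\phi\|_{\C^{2,\nu}}.\]
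\end{lemma}

\textbf{Proof.}
The operator $\mathcal H$ is elliptic and self-adjoint. Its kernel is spanned by $\iota_yF_{\sigma_0}$ and the sections $\xi^\#$. With $F=F_{\sigma_0}$, we have
\[\int\langle\upsilon(\sigma_0),\xi^\#\rangle=\int V\langle F,[F,u_\xi]\rangle=0.\]
By (\ref{conf}) and (\ref{trans}), $\int\langle\upsilon(\sigma_0),\iota_yF\rangle\neq0$. So $\upsilon(\sigma_0)$ and the $\xi^\#$ span a complement of the range of $\mathcal H$. \qed \\

Consider the set
\[\mathcal B_\eps=\{(b,\phi):\ \|b\|_X\leq\eps^{2-\nu},\ \|\phi\|_{\C^\nu}\leq\eps^{1-4\nu}\}.\]
It is convex, and compact in the topology of $\C^{1,\nu}\times\C^0$. Given $(b,\phi)\in\mathcal B_\eps$, let $(\eta,t,\xi)$ be the triple which Lemma 6.1 assigns to $\mathbb S\phi$, and let $\zeta=\mathbb G\phi$. Then $\eta$ is smooth. For small $\eps$, (\ref{heat}) gives
\begin{equation}\label{sizes}
\|\eta\|_{\C^{4,\nu}}\leq\eps^{\frac12},\qquad|t|+|\xi|\leq C\eps^{1-4\nu},\qquad\|\zeta\|_{\C^{1,\nu}}\leq\eps.
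\end{equation}
Let $A$ be the approximate solution for $\sigma=\exp_{\sigma_0}\eta$, and put
\[a=b+Z\zeta,\qquad u=\chi\,s_\eps^*u_\xi+(1-\chi)\xi,\qquad f=t\eps^2\chi\,s_\eps^*V+f_0.\]
The function $f_0$ is needed only for Theorem 1.1(ii). We assume that
\begin{equation}\label{f0}
\|f_0\|_{\C^2}\leq c_0,\qquad\nabla f_0=0\text{ on }S,\qquad|\nabla^2f_0|\leq\eps\text{ for }r\leq\eps^{\frac12}.
\end{equation}
Define $e=e(b,\phi)$ by
\begin{equation}\label{eq}
D_{A+a}^*F_{A+a}-\iota_{\nabla f}F_{A+a}+D_{A+a}(D_A^*a+u)=\mathbb T(b,\phi)+e,
\end{equation}
and let $\Psi_\eps(b,\phi)=-\mathbb T^{-1}e$ be the pair given by Proposition 5.3.

\begin{proposition}
If $c_0$ and $\eps$ are small, then $\Psi_\eps$ maps $\mathcal B_\eps$ into itself. It is jointly continuous in $(b,\phi)$ and $f_0\in\C^2$. At a fixed point, $A+a$ is a Yang-Mills connection for $e^{2f/m}g$, and it is smooth wherever $f$ is.
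\end{proposition}

\textbf{Proof.}
We have $e=e_1+e_2+e_3$, where
\begin{align*}
e_1&=D_A^*F_A-\iota_{\nabla f}F_A+D_Au-Z\mathbb S\phi,\\
e_2&=-\iota_{\nabla f}(F_{A+a}-F_A)+[a,u],
\end{align*}
and $e_3=a*\nabla_Aa+a*a*a$ is the part of $D_{A+a}^*F_{A+a}+D_{A+a}D_A^*a$ of degree at least two in $a$. No second derivatives of $a$ occur, and $\mathbb G:\C^0\to\C^{1,\nu}$ is bounded. This proves the continuity. \\

We have $e_1=O(\eps^2\rho^{-3})$. By (\ref{f0}), $\iota_{\nabla f_0}F_A=O(\eps\rho^{-1})$, so its projection is $O(\eps^{1-2\nu})$ by (\ref{Pi}) with $\mu=1+\nu$. Furthermore,
\[-\iota_{\nabla(f-f_0)}F_A+D_Au=\chi\,s_\eps^*\big(-t\,\partial_rV\,\iota_{\partial_r}F_\sigma+\xi^\#\big)+O(\eps^2\rho^{-2}).\]
Lemma 4.2 and Proposition 4.3 now give, in $\C^\nu(S)$,
\[\Pi e_1=\tau(\sigma)+t\,\upsilon(\sigma)+\xi^\#(\sigma)-\mathbb S\phi+O(\eps^{1-2\nu})=O(\eps^{1-2\nu}).\]
Indeed, $\tau(\sigma_0)=0$, the terms linear in $(\eta,t,\xi)$ cancel $\mathbb S\phi$, and the quadratic remainder is $O(\eps)$ by (\ref{sizes}). \\

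Next, $\|Z\zeta\|_{\C^{1,\nu}_3}\leq C\eps^3$ and $\nabla f=O((c_0+|t|)\rho)$. So for small $\eps$,
\[e_2=O(\eps^3\rho^{-3})+O(c_0\,\eps^{2-\nu}\rho^{-1-\nu}),\qquad\|\Pi e_2\|_{\C^\nu}\leq C\eps^{1-\nu}.\]

Finally, $\|Z\zeta\|_{\C^{1,\nu}_1}\leq C\eps$ and $\|b\|_{\C^{1,\nu}_1}\leq C\eps^{2-2\nu}$. So the terms of $e_3$ which are cubic or involve $b$ are $O(\eps^{3-2\nu}\rho^{-3})$. In the remaining term, the horizontal derivatives, the cut-off and the deviation from the flat metric contribute $O(\eps^6\rho^{-6})$. By Lemma 2.2(iii),
\[e_3=\eps^{-2}\chi\,s_\eps^*\big(D_\sigma^*[\zeta\wedge\zeta]^+\big)+O(\eps^{3-2\nu}\rho^{-3})=O(\eps^2\rho^{-3}).\]
Lemmas 2.2(ii) and 4.2 give $\|\Pi e_3\|_{\C^\nu}\leq C\eps^{1-3\nu}$. \\

In total, $\|e\|_Y\leq C\eps^2+Cc_0\eps^{2-\nu}$ and $\|\Pi e\|_{\C^\nu}\leq C\eps^{1-3\nu}$. By Proposition 5.3, $\Psi_\eps(b,\phi)\in\mathcal B_\eps$. \\

At a fixed point, put $\tilde A=A+a$ and $w=D_A^*a+u$. Then (\ref{eq}) becomes $D_{\tilde A}^*(e^fF_{\tilde A})+e^fD_{\tilde A}w=0$. We pair this with $D_{\tilde A}w$ and integrate. Since $\langle F_{\tilde A},[F_{\tilde A},w]\rangle=0$, we obtain $D_{\tilde A}w=0$. So $\tilde A$ is Yang-Mills. Smoothness follows because the left hand side of (\ref{eq}) is elliptic in $a$. \qed \\

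\textbf{Proof of Theorem 1.1.}
On $\mathcal B_\eps$ we have $\|a\|_{\C^{1,\nu}_1}+\|F_{A+a}-F_A\|_{L^2}\leq C\eps$. In view of (\ref{curv}) and (\ref{sizes}), the connections $A+a$ therefore bubble along $S$ as $\eps\to0$, with bubbles $\sigma_0(x)$. \\

For (i), take $V=\frac m2r^2$ and $f_0=0$, and apply Schauder's fixed point theorem. \\

For (ii), take $V$ of the second kind, $\eps_1$ small, and $\eps_{k+1}=\eps_k^2$. A point of $\prod_k\mathcal B_{\eps_k}$ determines numbers $t_k$ with $|t_k|\leq C\eps_k^{1-4\nu}$. Put
\[f=\sum_kt_k\,\eps_k^2\,V(r/\eps_k).\]
Then $f=O(r^{2+\alpha})$ and $\|f\|_{\C^{2,\alpha}}\leq C\sum_k\eps_k^{1-4\nu-\alpha}$, and $f$ depends continuously on the point. In the $k$-th factor, let $f_0$ be this sum without its $k$-th term. The terms of index less than $k$ vanish for $r\leq\eps_k^{1/2}$. Those of index greater than $k$ have total $\C^2$-norm at most $C\eps_k^{2-8\nu}$. So (\ref{f0}) holds. The maps $\Psi_{\eps_k}$ thus define a continuous self-map of the compact convex set $\prod_k\mathcal B_{\eps_k}$. By Tychonoff's fixed point theorem it has a fixed point. The resulting connections are all Yang-Mills for $e^{2f/m}g$. \qed

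\section{The balancing condition in charge one}

In this section and the next, $G=SU(2)$ and the charge is one. We identify $\R\oplus\Lambda^2_+\R^4$ with $\mathbb H$. It acts by left multiplication on $\R^4$ and on the positive spinors $W\cong\mathbb H$. The classification of instantons of charge one (see \cite{DK} and \cite[Section 3]{Wa2}) says that
\[\mathcal M=\R^4\times(W\setminus\{0\})/\pm1.\]
The instanton $(v,\pm\psi)$ has $|F|^2=48|\psi|^4(|\psi|^2+|y-v|^2)^{-4}$. The map $y\mapsto w+\beta y$ with $\beta\in\mathbb H\setminus\{0\}$ carries it to $(w+\beta v,\pm\beta\psi)$. Changes of framing multiply $\psi$ on the right by unit quaternions. A section of $\mathbf M$ reduces the structure group of $N$ to $SU(2)$. It therefore determines a spin structure on $N$, for which it lifts to a pair $(v,\psi)$.

\begin{proposition}
We have
\[\E(v,\psi)=2\pi^2\int_S\big(|\nabla v|^2-Q(v,v)\big)+4\pi^2\int_S\big(|\nabla\psi|^2-\tfrac14\tr Q\,|\psi|^2\big).\]
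\end{proposition}

\textbf{Proof.}
Direct integration gives $\int|F|^2=8\pi^2$ and $\int|y-v|^2|F|^2=16\pi^2|\psi|^2$. By Lemma 2.2(i), the tangent vector $(w,\beta\psi)$ is $-\iota_XF$ with $X=w+\beta(y-v)$. By (\ref{conf}), its squared norm is $4\pi^2|w|^2+8\pi^2|\beta\psi|^2$. Also, $\int Q(y,y)|F|^2=8\pi^2Q(v,v)+4\pi^2|\psi|^2\tr Q$. \qed \\

A nowhere vanishing spinor $\psi$ amounts, up to sign, to an $SU(2)$-structure and the function $\lambda=|\psi|$. In the trivialization given by $\psi/\lambda$, the spin connection is $d+\theta$, where $\theta$ has values in $\mathrm{Im}\,\mathbb H=\Lambda^2_+N$. Up to sign, this is the form in (\ref{bal}). With the Hilbert-Schmidt norm on $\Lambda^2_+N$, we obtain
\begin{equation}\label{spinor}
\nabla^*\nabla\psi=-\Delta\lambda+\tfrac14|\theta|^2\lambda-\lambda^{-1}\dv(\lambda^2\theta).
\end{equation}
Taking real and imaginary parts, and $v=0$, we see that conditions (b) and (c) of Theorem 1.2 are equivalent.

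\begin{lemma}
(i) Let $\vartheta\in\Omega^1(S,\mathfrak{so}(N))$, and let $P$ be a symmetric endomorphism of $N$. There is a metric $g'$, equal to $g$ on $TM|_S$, for which $S$ is minimal, the normal connection is $\nabla+\vartheta$, and $Q$ is replaced by $Q+P$. It differs from $g$ only in a prescribed neighborhood of the support of $(\vartheta,P)$, and tends to $g$ smoothly as $(\vartheta,P)\to0$. \\

(ii) There are arbitrarily small trace-free $P$, supported in a given non-empty open subset of $S$, for which $\nabla^*\nabla-Q-P$ is invertible.
\end{lemma}

\textbf{Proof.}
(i) Define an automorphism $I$ of $TM$ by $Ie_\alpha=e_\alpha$ and $Ie_i=e_i+\chi\,\vartheta(e_i)y$. Near $S$ it maps the horizontal lifts for $\nabla+\vartheta$ to the $e_i$. Since $\vartheta(e_i)y\perp y$, the metric $g(I\cdot,I\cdot)$ has the same Fermi coordinates as $g$. It satisfies (\ref{fermi}) with the new horizontal lifts. Now multiply it by $\exp(-\chi P(y,y)/m)$. This preserves the $1$-jet along $S$ and subtracts $P$ from the second variation of area. The support of $\chi$ may be taken arbitrarily small. \\

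(ii) Among all such $P$ in a given open neighborhood of $0$, choose one for which the kernel has least dimension. Suppose that $v\neq0$ lies in the kernel. Let $P'=c\,(v\otimes v-\frac14|v|^2)$, where $c\geq0$ is a bump function in the given set. By unique continuation, $\int P'(v,v)>0$. By first order perturbation theory, $P+sP'$ has a smaller kernel for small $s\neq0$, a contradiction. \qed \\

\textbf{Proof of Theorem 1.2, (c) implies (a).}
For $s$ near $1$, use Lemma 7.2(i) to replace $\theta$ by $s\theta$ and $\tr Q$ by $\tr Q+(s^2-1)|\theta|^2$. By (\ref{spinor}), $\lambda$ still lies in the kernel of $\mathcal L_s=\nabla^*\nabla-\frac14\tr Q$. For $q:S\to\mathbb H$, we find
\[\lambda\,\mathcal L_s(\lambda q)=-\dv(\lambda^2\nabla q)-2s\lambda^2\sum_i\theta_i\nabla_iq.\]
Since $\dv(\lambda^2\theta)=0$, the right hand side maps functions modulo constants to functions of mean zero. It is an isomorphism for $s=0$. By the analytic Fredholm theorem, it is an isomorphism for all $s$ outside a discrete set. For such $s$ we have $\ker\mathcal L_s=\lambda\mathbb H$, which consists of dilations and changes of framing. \\

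By Lemma 7.2(ii), we can then make the Jacobi operator invertible without changing $\mathcal L_s$. So there are metrics $g_k'\to g$ for which $S$ is minimal and $(0,\lambda)$ is a non-degenerate balanced section. Apply Theorem 1.1(i) to each $g_k'$, and let $\eps_k\to0$ sufficiently fast. \qed

\section{Necessity of the balancing condition}

Assume condition (a) of Theorem 1.2. After pulling back by diffeomorphisms which tend to the identity, we may assume that all $g_k$ have the same Fermi coordinates on $\{r\leq2\}$. We usually drop the index $k$. Constants are independent of $k$, and $o(1)$ refers to $k\to\infty$. \\

Near $S$ we split $TM$ into the tangent spaces of the fibres and their $g_k$-orthogonal complements. Components now refer to orthonormal frames adapted to this splitting. Accordingly, $F=F^\perp+E+F^h$ is the sum of its vertical, mixed and horizontal parts. We put $F'=E+F^h$, and write $F^+$ for the self-dual part of $F^\perp$. \\

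The first lemma holds for every $G$, and only uses that $A_k$ becomes trivial outside $S$.

\begin{lemma}
Let $\Omega=\{r\geq1\}$ and $p>n$. For large $k$ there is a piecewise smooth $\C^1$ trivialization over $M\setminus S$ in which $A(\partial_r)=0$ for $r\leq1$ and $\|A\|_{W^{1,p}(\Omega)}\leq C\|F\|_{L^p(\Omega)}$. If $|F|\leq Kr^{-2-s}$ for some $s>0$, then $|A|\leq CKr^{-1-s}$.
\end{lemma}

\textbf{Proof.}
By the local slice theorem \cite[Theorem F]{We}, a connection which is small in $W^{1,p}(\Omega)$ is gauge equivalent to a small one with $d^*A=0$ in $\Omega$ and $A(\partial_r)=0$ on $\partial\Omega$. As $S$ has codimension four, $H^1(\Omega;\R)=0$. Hence
\[\|A\|_{W^{1,p}}\leq C\|dA\|_{L^p}\leq C\|F\|_{L^p}+o(1)\|A\|_{W^{1,p}}.\]
Extend the trivialization inwards by parallel transport along rays. The last claim follows by integrating $L_{\partial_r}A=\iota_{\partial_r}F$. \qed \\

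The stress-energy tensor $T(X,Y)=\langle\iota_XF,\iota_YF\rangle-\frac12|F|^2\langle X,Y\rangle$ of a Yang-Mills connection is divergence free. So $\int_M\langle T,\nabla X\rangle=0$ for every Lipschitz vector field $X$. By (\ref{conf}) and its self-dual analogue,
\begin{equation}\label{T}
\begin{aligned}
&T_{\alpha\beta}=O(|F^+||F|+|F'|^2),&&\textstyle\sum_\alpha T_{\alpha\alpha}=-|E|^2-2|F^h|^2,\\
&T_{i\alpha}=\langle E_i,\iota_{e_\alpha}F^\perp\rangle+O(|F'|^2),&&T_{ij}=-\tfrac12|F^\perp|^2\delta_{ij}+O(|F'|^2).
\end{aligned}
\end{equation}

\begin{lemma}
Let $X=\beta(x)y+\eps w(x)$, where $\beta\in\R\oplus\Lambda^2_+N$ has real part $\mu$. Suppose that $|\beta|+|w|\leq C$ and $1+|\nabla\beta|+|\nabla w|\leq\omega(x)$. Put $X_i=(\nabla_i\beta)y+\eps\nabla_iw$. Then
\begin{align*}
\langle T,\nabla X\rangle={}&\sum_i\langle E_i,\iota_{X_i}F^\perp\rangle-\mu(|E|^2+2|F^h|^2)+\tfrac12Q(y,X)|F^\perp|^2\\
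&+O(\rho^2|F^+||F|)+O\big(\omega\rho\,(|F'|+\rho|F|)^2\big).
\end{align*}
For $X=y$ we may replace $\rho$ by $r$. In particular,
\begin{equation}\label{virial}
-\langle T,\nabla y\rangle\geq\tfrac12|F'|^2-Cr^2|F|^2.
\end{equation}
\end{lemma}

\textbf{Proof.}
By (\ref{fermi}), the vertical block of $L_Xg$ is $2\mu\,\delta_{\alpha\beta}+O(\rho^2)$. The mixed block is $\langle X_i,e_\alpha\rangle+O(\omega\rho^2)$. The horizontal block is $O(\rho)$, with trace $-2Q(y,X)+O(\rho^3)$. Now use (\ref{T}). \qed \\

Let $\varsigma$ be the product of a cut-off function in $x$ and a cut-off function in $r$ which is constant near $r=0$. Testing with $\varsigma^2y$, and using (\ref{virial}) and $|T_{i\alpha}|\leq C|F||F'|$, we obtain
\begin{equation}\label{cacc}
\int\varsigma^2|F'|^2\leq C(\varsigma)\int_{\operatorname{supp}\varsigma}r^2|F|^2.
\end{equation}
This estimate holds uniformly after magnifying the metric.

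\begin{proposition}
We have $|F|+\rho|\nabla F|\leq C\eps^{3/2}\rho^{-7/2}$.
\end{proposition}

\textbf{Proof.}
We first claim that $\rho^2|F|(p_k)\to0$ whenever $\ell=\rho(p_k)$ satisfies $\ell/\eps\to\infty$. We may assume that $\ell\to0$. Let $x_k\in S$ be closest to $p_k$, and let $\omega_m$ be the volume of the unit ball in $\R^m$. The monotonicity formula \cite{Pr} and the convergence of the energy measures give
\[(3\ell)^{-m}\int_{B_{3\ell}(x_k)}|F|^2\leq8\pi^2\omega_m+o(1).\]
By the definition of bubbling, each normal disc of radius $(\eps\ell)^{1/2}$ has energy at least $8\pi^2-o(1)$. So these discs account for all of the right hand side, and $\ell^{-m}\int_{B_{\ell/2}(p_k)}|F|^2\to0$. The claim follows from the $\eps$-regularity theorem \cite{Na}. With the convergence at scale $\eps$, it implies $\rho^2|F|\leq C$. Interior estimates then bound $\rho|\nabla F|$ by the nearby supremum of $|F|$. \\

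It remains to show that $\Lambda=\sup\eps^{-s}\rho^{2+s}|F|$ is bounded, first for $s=\frac34$ and then for $s=\frac32$. Suppose that $\Lambda\to\infty$. Let the supremum be attained at $p_k$, and put $\ell=\rho(p_k)$. Then $\ell/\eps\to\infty$. If $\ell\to0$, we magnify by $\ell^{-1}$ around the closest point of $S$ and put $\epsilon=\eps/\ell$. If $\ell$ is bounded from below, we put $\epsilon=\eps$. By the claim, $\delta:=\Lambda\epsilon^s\to0$. \\

In the gauge of Lemma 8.1 we have $|F|\leq\delta r^{-2-s}$ and $|A|\leq C\delta r^{-1-s}$. So a subsequence of $F/\delta$ converges, in $L^1_{loc}$ and locally uniformly on $\{r>0\}$, to a form $\Phi\neq0$ on $\R^m\times\R^4$ or on $M$. On $\{r>0\}$ we have $d^*\Phi=0$ and $\Phi=da$, where $|\Phi|\leq r^{-2-s}$ and $|a|\leq Cr^{-1-s}$. Since $a=o(r^{-3})$, the equation $\Phi=da$ holds across $\{r=0\}$ in the sense of distributions. \\

Suppose that the same is true of $d^*\Phi=0$. Then $\Phi$ is harmonic and exact. It vanishes on $M$ by Hodge theory, and on $\R^m\times\R^4$ by the mean value property. This is the desired contradiction. \\

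For $s=\frac34$, the equation $d^*\Phi=0$ does extend, because $\Phi=o(r^{-3})$. Now let $s=\frac32$, and let $\gamma$ be a test $1$-form. By adding an exact test form we may assume that $\gamma^\perp=O(r)$. The case $s=\frac34$, Lemma 8.1 and (\ref{cacc}) give, on bounded sets,
\[\|rF\|_{L^2}+\|A\|_{L^2}+\|F'\|_{L^2}\leq C\epsilon^{\frac34}.\]
We test the Yang-Mills equations with $\chi_\epsilon\gamma$, where $\chi_\epsilon=1-\chi(r/\epsilon)$. Since $\|d\chi_\epsilon\|_{L^2}\leq C\epsilon$ on bounded sets, we obtain
\[\Big|\int\chi_\epsilon\langle F,d\gamma\rangle\Big|\leq C\int_{\operatorname{supp}\gamma}(|d\chi_\epsilon|+|A|)(|F'|+r|F|)\leq C\epsilon^{\frac32}=\frac{C\delta}{\Lambda}.\]
Dividing by $\delta$, we conclude that $\int\langle\Phi,d\gamma\rangle=0$. \qed \\

From now on, integrals are taken over $\{r<1\}$. Cutting off a quadratic expression in $F$ and $\nabla F$ with $\chi$ causes an error $O(\eps^3)$. The parts $F^+$ and $F'$ vanish for every bubble. So Proposition 8.3 and (\ref{cacc}) imply
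\begin{equation}\label{small}
|F^+|+|F'|\leq o(1)\,\eps^{\frac54}\rho^{-\frac{13}4},\qquad\int|F'|^2\leq C\eps^2.
\end{equation}
Let $\mathcal D=D_A^*\oplus D_A^+$, acting on vertical $1$-forms along the flat fibres.

\begin{proposition}
For $2\leq R\leq\eps^{-1}$, we have
\[\int_{r>R\eps}|F'|^2\leq\frac{C\eps^2}{\log R},\qquad\int|F^h|^2=o(\eps^2),\qquad\sum_i\int|\mathcal DE_i|^2=o(1).\]
\end{proposition}

\textbf{Proof.}
We project the Bochner formula $\nabla^*\nabla F_{ab}=-2\sum_c[F_{ca},F_{cb}]+O(|F|)$ onto the parts of $F$. The vertical derivatives of the projections are $O(r)$. By the Bianchi identity, the horizontal derivatives of $F$ are $O(|\nabla F'|+|F|)$. So all commutators are bounded by a multiple of
\[\Upsilon=|F'|^2+|\nabla F'|+\eps^{\frac32}\rho^{-\frac72}.\]
Since $\Lambda^2_+$ and $\Lambda^2_-$ commute, we get
\begin{equation}\label{boch}
\begin{aligned}
&|\nabla^*\nabla F^+|\leq C|F^+|^2+C\Upsilon,\qquad|\nabla^*\nabla F^h|\leq C\Upsilon,\\
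&\Big|(\nabla^*\nabla E)_{i\alpha}+2\sum_\beta[F_{\beta\alpha},E_{i\beta}]\Big|\leq C\Upsilon.
\end{aligned}
\end{equation}
Testing the equations for $E$ and $F^h$ with $\rho^2E$ and $\rho^2F^h$ gives $\int\rho^2|\nabla F'|^2\leq C\eps^2$. By (\ref{small}) and the Cauchy-Schwarz inequality, it follows that
\begin{equation}\label{ups}
\int\rho^{-\frac32}\Upsilon\leq C\eps^{\frac12},\qquad\int|F'|\,\Upsilon+|F^+||F'|^2=o(1).
\end{equation}

Kato's inequality gives $-\Delta|F^+|\leq o(1)\rho^{-2}|F^+|+C\Upsilon$. We test this with $\chi\rho^{-3/2}$ and use $-\Delta\rho^{-3/2}\geq\frac34\rho^{-7/2}-C\rho^{-3/2}$. The result is $\int\rho^{-7/2}|F^+|\leq C\eps^{1/2}$. Hence $\int|F^+||F|\leq C\eps^2$, and (\ref{T}) shows that $\int|T(\partial_r,\partial_r)|\leq C\eps^2$. \\

Now test the conservation law with $\chi\varsigma y$, where $\varsigma=\min\{1,\log_+(r/\eps)/\log R\}$. By (\ref{virial}) and Proposition 8.3,
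\[\int\varsigma|F'|^2\leq\frac C{\log R}\int\Big(|T(\partial_r,\partial_r)|+\log_+(r/\eps)\,r^2|F|^2\Big)+C\eps^3\leq\frac{C\eps^2}{\log R}.\]
This is the first assertion. \\

By (\ref{boch}) and (\ref{ups}), $\int|\nabla F^h|^2=o(1)$. Hardy's inequality on the fibres gives $\int r^{-2}|F^h|^2=o(1)$. Together with the first assertion, this proves the second. \\

Finally, pair the last equation in (\ref{boch}) with $E$, integrate by parts, and discard the horizontal derivatives. By (\ref{weitz}) and (\ref{ups}), this yields $\sum_i\int|\mathcal DE_i|^2=o(1)$. The passage to the flat fibres is harmless: it costs at most $C\int\big(\rho|\nabla E|^2+\rho^{-1}|E|^2\big)\leq C\eps$. \qed \\

We pull back by $(x,y)\mapsto(x,\eps y)$, in the gauge of Lemma 8.1. Let $B_k(x)$ be the resulting connection on the ball of radius $\eps^{-1}$ in $N_x$. Let $\hat F$ and $\hat E_i$ be the pull-backs of the vertical forms $F^\perp$ and $E_i$, extended by zero to $N$. We compare them with elements of $\mathbf M$ in radial gauge.

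\begin{proposition}
There are $\C^1$ sections $\sigma_k$ of $\mathbf M$, with values in a fixed compact set, such that
\[\sup_x\int_{N_x}(1+|y|^2)\,|\hat F-F_{\sigma_k}|^2\to0,\qquad\sum_i\int_N|\hat E_i-\nabla_i\sigma_k|^2\to0.\]
\end{proposition}

\textbf{Proof.}
Let $x_k\to x$. We have $|B_k|\leq C|y|^{-5/2}$. So the transformations between our gauge and the gauge in the definition of bubbling subconverge locally uniformly on $N_x\setminus\{0\}$. The curvatures then converge in our gauge. By radial integration, $B_k(x_k)$ converges locally uniformly on $N_x\setminus\{0\}$ to the radial gauge of an element of $\mathbf M_x$. By Proposition 8.3, all such limits lie in a compact subset of $\mathbf M$. \\

Let $\mathcal A=\{1<|y|<2\}$, and let $\jmath:\mathcal M\to H^{-1}(\mathcal A)$ be the restriction of the radial gauge. For a $1$-form $z$, put $Iz=\int_{|y|}^\infty z(\partial_r)\,dr$, the integral being taken along rays. This defines a bounded operator $I:L^2(\R^4)\to L^2(\mathcal A)$, and
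\[d\jmath(z)=z+D_BIz\qquad\text{for }z\in\K_B.\]
The radial gauge is real analytic in $y\neq0$ and $B$. Hence $\jmath$ is injective. If $d\jmath(z)=0$, then $z=-D_BIz$ on all of $\R^4\setminus\{0\}$, and $D_B^*z=0$ forces $z=0$. So $\jmath$ is an $SO(4)$-equivariant embedding on every compact domain. We define $\sigma_k(x)$ as the nearest point projection of $B_k(x)|_{\mathcal A}$ to the image of a large invariant compact domain. Then $\sigma_k(x_k)$ and $B_k(x_k)$ have the same limits. The first assertion follows by dominated convergence. \\

Let $d_k(x)$ be the $L^2$-distance of $(\hat E_i(x))_i$ from $(\K_{\sigma_k(x)})^m$. We claim that $d_k\to0$ in $L^2(S)$. By (\ref{small}) and Proposition 8.4, there are $\Lambda_k\to\infty$ such that
\[n_k(x)=1+\int_{|y|<1/\eps}\Big((\log(2+|y|))^{\frac12}|\hat E|^2+\Lambda_k|\mathcal D\hat E|^2\Big)\,dy\]
is bounded in $L^1(S)$. If the claim fails, then $d_k(x_k)^2\geq c\,n_k(x_k)$ at suitable points $x_k$, along a subsequence. Elliptic estimates and the logarithmic weight show that $\hat E(x_k)/d_k(x_k)$ subconverges strongly in $L^2(\R^4)$. The limit is annihilated by $\mathcal D$. So it lies in $(\K_B)^m$, where $B=\lim\sigma_k(x_k)$. But its distance from this space is $1$. This proves the claim. \\

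The form $E_i$ differs by $O(r|F'|+r^2|F|)$ from the vertical part of the contraction of $F$ with the horizontal lift of Section 4. This difference is $o(\eps)$ in $L^2$. Moreover, $A=O(\eps^{3/2})$ on $\{r=1\}$. Since $A(\partial_r)=0$, it follows that
\[\nabla_iB_k=\hat E_i+D_{B_k}I\hat E_i+o(1)\qquad\text{in }L^2(S,H^{-1}(\mathcal A)).\]
By the claim, the right hand side is $d\jmath(\pr\hat E_i)+o(1)$. Applying the differential of the nearest point projection, we get $\nabla_i\sigma_k=\pr\hat E_i+o(1)=\hat E_i+o(1)$ in $L^2(N)$. \qed \\

\textbf{Proof of Theorem 1.2, (a) implies (b).}
There are only finitely many spin structures on $N$. After passing to a subsequence, we may thus write $\sigma_k=(v_k,\psi_k)$ for a fixed one. By Proposition 8.5 and (\ref{small}), $v_k$ and $\psi_k$ are bounded in $W^{1,2}\cap L^\infty$, and $|\psi_k|\geq c>0$. \\

Given a smooth spinor $\varphi$, define $\beta\in\R\oplus\Lambda^2_+N$ by $\beta\psi_k=\varphi$. We test the conservation law with $\chi\,\beta(y-\eps v_k)$. Lemma 8.2 applies with $\omega$ bounded in $L^2(S)$. By (\ref{small}) and Proposition 8.3,
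\begin{align*}
&\int\rho^2|F^+||F|=o(\eps^2),\qquad\int\omega\rho^3|F|^2\leq C\eps^3|\log\eps|,\\
&\int\omega\rho|F'|^2\leq o(1)\,\eps^{\frac54}\,\|\omega\rho^{-\frac94}\|_{L^2}\,\|F'\|_{L^2}=o(\eps^2).
\end{align*}
Replacing $g_k$ by the corresponding metric $g_0$ causes errors of the same form. We divide by $\eps^2$ and use Propositions 8.4 and 8.5. With $X=\beta(y-v_k)$ and $X_i=(\nabla_i\beta)y-\nabla_i(\beta v_k)$, we obtain
\[\int_N\Big(\sum_i\langle\nabla_i\sigma_k,\iota_{X_i}F_{\sigma_k}\rangle-\mu\,|\nabla\sigma_k|^2+\tfrac12Q(y,X)|F_{\sigma_k}|^2\Big)\to0.\]

Let $\Phi_t$ be the flow of $X$. By Lemma 2.2(i),
\[\nabla_i(\Phi_t^*\sigma_k)=\Phi_t^*\big(\nabla_i\sigma_k+t\,\iota_{X_i}F_{\sigma_k}+O(t^2)\big).\]
Also, $\Phi_t^*$ multiplies the squared $L^2$-norm of a $1$-form on a fibre by $e^{-2\mu t}$. So the last integral is the derivative of $\E(\Phi_t^*\sigma_k)=\E(v_k,e^{-t\beta}\psi_k)$ at $t=0$. By Proposition 7.1,
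\[\int_S\Big(\langle\nabla\psi_k,\nabla\varphi\rangle-\tfrac14\tr Q\,\langle\psi_k,\varphi\rangle\Big)\to0.\]
A subsequence of $\psi_k$ converges weakly in $W^{1,2}$ and almost everywhere. The limit $\psi$ is a weak solution of the equation in (b). Hence it is smooth, and $|\psi|\geq c$. \qed

\section{Examples}

In this section $\mathcal M$ is the moduli space for $SU(2)$ and charge $\kappa$.

\begin{lemma}
Suppose that $Q=0$. There is a non-degenerate balanced section in each of the following cases. \\

(i) $\kappa=1$, and the normal holonomy group is a non-trivial subgroup of $SU(2)$. \\

(ii) $N=L\oplus L^{-\kappa}$ as a bundle with connection, where the holonomy group of the line bundle $L$ is dense in $U(1)$.
\end{lemma}

\textbf{Proof.}
In case (i) the spinor bundle has a parallel frame, while $N$ has no non-zero parallel section. The assertion follows from Proposition 7.1. \\

In case (ii) we use the description of $\mathcal M$ in \cite{Do}. It consists of the stable and costable quadruples $B_1,B_2\in\mathrm{End}(\mathbb C^\kappa)$, $i:\mathbb C^2\to\mathbb C^\kappa$, $j:\mathbb C^\kappa\to\mathbb C^2$ with $[B_1,B_2]+ij=0$, modulo $GL_\kappa(\mathbb C)$. The group acts freely, and the equation is cut out transversally. The rotation $(t,t^{-\kappa})$ of $\mathbb C^2$ acts by $(tB_1,t^{-\kappa}B_2,i,t^{1-\kappa}j)$; see \cite[Section 2]{NY}. \\

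Let $f_1,\dots,f_\kappa$ and $w_1,w_2$ be the standard bases. Put $B_1f_l=f_{l+1}$ for $l<\kappa$, $iw_1=f_1$ and $jf_\kappa=w_2$, and let all other entries vanish. This quadruple is stable and costable. The rotation acts on it as $\mathrm{diag}(1,t,\dots,t^{\kappa-1})$ does, so it is a fixed point. With $p=1+t+\dots+t^{\kappa-1}$, the character of its tangent space is
\[(t+t^{-\kappa}-1-t^{1-\kappa})\,p\bar p+2\bar p+2t^{1-\kappa}p=(2+t^\kappa+t^{-\kappa})\,\bar p.\]
Hence the invariant subspace has real dimension four. \\

The fixed point defines a parallel section $\sigma_0$, at which the Hessian of $\E$ is $\nabla^*\nabla$. Its kernel is therefore four-dimensional. The instanton is irreducible, so the dilations and changes of framing also span four dimensions. \qed

\begin{lemma}
Suppose that $N$ has an $SU(2)$-structure. Then there is a metric near $S$ for which $S$ is totally geodesic, the normal holonomy lies in $SU(2)$, $\tr Q=0$, and some Killing field is not everywhere tangent to $S$.
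\end{lemma}

\textbf{Proof.}
The $SU(2)$-structure makes $N$ a left $\mathbb H$-module. Let $v$ be a section transverse to zero, with zero set $\Sigma$, and let $N_0=N|_\Sigma$. Near $\Sigma$ we may identify $S$ with $N_0$, and $N$ with the pull-back of $N_0$, in such a way that $v(x)=x$. \\

We build a neighborhood of $S$ from two pieces. Near $\Sigma$ we use $N_0\oplus N_0$, with $S=N_0\oplus0$ and with the rotations $R_s$ which mix the two summands. Away from $\Sigma$ we use $(S\setminus\Sigma)\times\R\times\mathrm{Im}\,\mathbb H$, with coordinates $(x,s,q)$ and the translations in $s$. We glue them near $S$ by the equivariant map $(x,s,q)\mapsto R_s(x,qx)$. The normal bundle of $S$ in the result is $N$, by means of $(s,q)\mapsto(s+q)v$. \\

On the first piece, take the metric defined by a metric on $\Sigma$ and an $SU(2)$-connection on $N_0$. It is invariant under $R_s$, and it has the form $g_0$ of Section 4, so $h=0$ and $Q=0$. Extend the induced metric and normal connection from a neighborhood of $\Sigma$ to a metric $g_S$ on $S$ and an $SU(2)$-connection on $N$. \\

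On the second piece, take
\[g_S+|v|^2(ds^2+|dq|^2)+\sum_idx_i\cdot\gamma_i,\]
where each $\gamma_i$ is a combination of $ds$ and the $dq_a$ with coefficients linear in $q$. Then $h=0$. The skew part of the normal connection is given by the vertical differentials of the $\gamma_i$, which are arbitrary. So we can realize the chosen connection. \\

Patch the two metrics by a partition of unity depending only on $x$. They agree on $TM|_S$, and $h$ and the normal connection are affine in the first derivatives of the metric. So these two quantities are unchanged, and the metric is invariant. Finally, $\tr Q$ vanishes near $\Sigma$. A conformal factor $\exp(c(x)|q|^2)$ makes it vanish everywhere. \qed \\

\textbf{Proof of Theorem 1.3(i).}
We first find a smooth metric $g$ and minimal submanifolds $S_k\to S$, each carrying a non-degenerate balanced section. We also find disjoint open sets $U_k$ such that $S_k$ meets $U_k$ and has positive distance from $\bigcup_{l\neq k}U_l$. \\

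If $N$ is trivial, start with a metric which is a product $S\times\R^4$ near $S$. Let $S_k=S\times\{y_k\}$, with distinct non-zero $y_k\to0$, and let $U_k$ be disjoint tubes around the $S_k$. A trivial line bundle has arbitrarily small connections with dense holonomy. By Lemma 7.2(i), a change of the metric inside $U_k$, of $\C^k$-norm at most $2^{-k}$, puts $S_k$ in the situation of Lemma 9.1(ii). \\

If $N$ has an $SU(2)$-structure and $\kappa=1$, start with the metric of Lemma 9.2, extended to $M$. Let $S_k$ be the image of $S$ under the Killing flow at small distinct times $s_k\searrow0$. Take a point of $S$ at which the Killing field is not tangent, and let $U_k$ be small balls around its images. By Lemma 7.2, an equally small change inside $U_k$ makes the Jacobi operator of $S_k$ invertible, and preserves $\tr Q$ and the normal connection. By Proposition 7.1, a parallel spinor then gives a non-degenerate balanced section. \\

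For each $k$, choose the unit of length in Sections 4 to 6 so small that the tube $\{r\leq3\}$ around $S_k$ misses all $U_l$ with $l\neq k$. Take $V$ of the first kind such that $f_k=\chi V$ is supported in $U_k$. Choose $T_k>0$ with $T_k\|f_k\|_{\C^k}\leq2^{-k}$. For fixed $k$, the metrics
\[\exp\Big(\frac2m\sum_{l\neq k}t_lf_l\Big)g,\qquad|t_l|\leq T_l,\]
form a $\C^\infty$-compact family and agree on the tube around $S_k$. \\

Choose $\eps_k$ so small that Proposition 6.2 applies to all these metrics with $f_0=0$, and that $|t|\leq T_k$ on $\mathcal B_{\eps_k}$. We also require that the energy measures of the connections $A+a$ lie within $1/k$ of $8\pi^2\kappa\,\mathcal H^m|_{S_k}$ in the dual of $\C^1$. A point of $\prod_k\mathcal B_{\eps_k}$ now determines all the $t_l$, and hence the background metric in each factor. As in Section 6, Tychonoff's theorem gives a common fixed point of the maps $\Psi_{\eps_k}$. The resulting connections are smooth, and all are Yang-Mills for the smooth metric $\exp(\frac2m\sum_lt_lf_l)\,g$. \qed \\

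\textbf{Proof of Theorem 1.3(ii).}
Choose a metric $g_S$ on $S$ and a connection on $N$ as in Lemma 9.1. Let $g$ be a smooth metric on $M$ such that, for $r\leq3$,
\[g(e_i,e_j)=(1+r^4)\,\delta_{ij},\qquad g(e_i,e_\alpha)=0,\qquad g(e_\alpha,e_\beta)=\delta_{\alpha\beta}.\]
Then $h=0$ and $Q=0$, so there is a non-degenerate balanced section. With $\varkappa=2r^4/(1+r^4)$, we have the exact formula
\[-\langle T,\nabla y\rangle=(1-\varkappa)(|E|^2+2|F^h|^2)+\tfrac m2\varkappa\,|F|^2.\]
Testing with $\chi y$, we find that every Yang-Mills connection satisfies
\begin{equation}\label{obs}
\int_{r<1}\big(|F'|^2+r^4|F|^2\big)\leq C\int_{r\geq1}|F|^2.
\end{equation}

Suppose that a sequence of non-flat Yang-Mills connections $A_k$ becomes trivial outside $S$. Then $\delta_k=\|F_{A_k}\|_{L^2(r\geq1)}$ is positive and tends to zero. By (\ref{obs}) and interior estimates, $F_{A_k}/\delta_k$ and its covariant derivative are locally bounded on $M\setminus S$. In the gauge of Lemma 8.1, subsequences of $A_k/\delta_k$ and $F_{A_k}/\delta_k$ therefore converge locally uniformly on $M\setminus S$. The limits $a$ and $\Phi$ satisfy $\Phi=da$, $d^*\Phi=0$ and $\int_{r\geq1}|\Phi|^2=1$. From (\ref{obs}) and Hardy's inequality along rays, we get
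\begin{equation}\label{fin}
\int_{r<1}\big(|\Phi'|^2+r^4|\Phi|^2+r^2|a|^2\big)<\infty.
\end{equation}

Let $\Omega$ be a smooth $2$-form with compact support in $M\setminus S$. By the Hodge decomposition on $M$, we have $\Omega=d\gamma+\Omega_0$ with $d^*\Omega_0=0$. After adding an exact form to $\gamma$, we may assume that $\gamma^\perp=O(r)$. Let $\chi_s=1-\chi(r/s)$. For small $s$,
\begin{align*}
\Big|\int\langle\Phi,\Omega\rangle\Big|&=\Big|\int\langle\Phi,d\chi_s\wedge\gamma\rangle+\langle d\chi_s\wedge a,\Omega_0\rangle\Big|\\
&\leq C\int_{s<r<2s}\big(|\Phi|+r^{-1}|\Phi'|+r^{-1}|a|\big)\\
&\leq C\Big(\int_{s<r<2s}\big(r^4|\Phi|^2+r^2|\Phi'|^2+r^2|a|^2\big)\Big)^{\frac12}.
\end{align*}
By (\ref{fin}), the right hand side tends to zero with $s$. Thus $\Phi=0$, a contradiction. \qed

\end{document}
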